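\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathfrak A}
\newcommand{\eps}{\varepsilon}
\newcommand{\cbar}{\overline\chi}
\renewcommand{\phi}{\varphi}

\title{The sixth moment of Dirichlet $L$-functions\\ for almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In \cite{So}, K. Soundararajan evaluated the fourth moment of $L(\frac12,\chi)$ over the primitive characters to any large modulus $q$. An earlier formula of Heath-Brown \cite{HB} had done this for almost all $q$. For prime $q$ the result is
\[
\sumstar_{\chi\bmod q}|L(\tfrac12,\chi)|^4\sim\frac q{2\pi^2}(\log q)^4,
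\]
and Young \cite{Y} has since obtained it with a power saving. The next case of the moment conjectures (see \cite{CGh}, \cite{CFKRS}) asserts that, for prime $q$,
\begin{equation}\label{conj}
\sumstar_{\chi\bmod q}|L(\tfrac12,\chi)|^6\sim42\,a_3\,q\frac{(\log q)^9}{9!},\qquad
a_3=\prod_p\Big(1-\frac1p\Big)^4\Big(1+\frac4p+\frac1{p^2}\Big).
\end{equation}

For a single modulus the known upper bounds for the sixth moment are too large by a power of $q$; see \cite{MZ} for recent work. More is known after summing over all moduli $q\le Q$. Huxley \cite{Hu} found the right upper bound. Conrey, Iwaniec and Soundararajan \cite{CIS} found an asymptotic formula with an extra average along the critical line, and Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR} removed that average. Both asymptotic formulae need $q$ to run over all integers with a smooth weight. They do not yield the conjecture along any sequence of moduli, nor its average over primes. Here we prove, unconditionally, that \eqref{conj} holds for almost all primes.

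\begin{theorem}
As $Q\to\infty$,
\[
\sum_{\substack{Q<q\le2Q\\ q\ \mathrm{prime}}}
\bigg|\frac1{q(\log q)^9}\sumstar_{\chi\bmod q}|L(\tfrac12,\chi)|^6-\frac{42a_3}{9!}\bigg|
=o\Big(\frac Q{\log Q}\Big).
\]
In particular \eqref{conj} holds as $q\to\infty$ through a set of primes of relative density one.
\end{theorem}

From now on $q$ is a prime in $(Q,2Q]$, $\E_q$ is the average over these primes, and $\E_\chi=\frac1{q-1}\sum^*_{\chi\bmod q}$. Put $\LL=\log Q$ and $\ell(y)=(\log y)/\LL$, and let $\omega_\chi$ be the root number of $L(s,\chi)$. Fix $0<\eps<1/100$ and a smooth decreasing function $g$ with $g(x)=1$ for $x\le\frac32-2\eps$ and $g(x)=0$ for $x\ge\frac32-\eps$. Define $B(\chi)$ and $C(\chi)$ by
\[
B(\chi)=\sum_m\frac{d_3(m)\chi(m)}{\sqrt m}g(\ell(m)),\qquad
L(\tfrac12,\chi)^3=B(\chi)+\omega_\chi^3\overline{B(\chi)}+C(\chi).
\]
The Theorem rests on three Propositions. In the first two the implied constants are absolute, and $Q$ is large in terms of $g$.

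\begin{proposition}
$\E_q\big|\E_\chi|B(\chi)|^2-21a_3\LL^9/9!\big|\ll\sqrt\eps\,\LL^9$.
\end{proposition}

\begin{proposition}
$\E_q\E_\chi|C(\chi)|^2\ll\eps\LL^9$.
\end{proposition}

\begin{proposition}
$\E_q\big|\E_\chi\overline\omega_\chi^3B(\chi)^2\big|=o(\LL^9)$.
\end{proposition}

\begin{proof}[Proof of the Theorem]
We have $|B+\omega^3\overline B|^2=2|B|^2+2\operatorname{Re}\overline\omega^3B^2$. By Cauchy's inequality and Propositions 1 and 2, the terms of $|L(\frac12,\chi)|^6$ involving $C$ have absolute mean $O(\sqrt\eps\LL^9)$. Hence
\[
\E_q\big|\E_\chi|L(\tfrac12,\chi)|^6-42a_3\LL^9/9!\big|\ll(\sqrt\eps+o(1))\LL^9,
\]
and $\eps$ may be taken arbitrarily small.
\end{proof}

The main difficulty is Proposition 3. It concerns the unbalanced sums, which an average along the critical line would remove. We write $B(\chi)^2$ in terms of products of six smooth character sums of lengths $Q^{x_1},\dots,Q^{x_6}$, and let $E(x)$ be the contribution of one such product. The large sieve just fails to show that $E(x)$ is small. Dualizing any three of the six sums turns $E(x)$ into a congruence sum. We twist by a small prime $p$, and show that on average only the terms in which $p$ cancels from the congruence matter (Proposition 4). Two different choices of the three sums then give two evaluations of the same twisted average. Comparing them shows that $E(x)$ hardly changes when length is moved from one variable to another. We repeat this until one of the six sums is empty. When the sums are too short for this, we use hyper-Kloosterman sums instead.

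Several ingredients have earlier sources. The removal of a thin range $C(\chi)$ by a sharp upper bound is the device of \cite{So}, and Lemma 4 refines, for divisor functions, an inequality of Wolke \cite{Wo}. The main term computation is close to those in \cite{CGo}, \cite{HS} and \cite{RS}. Lemma 6 uses the trace and multiplicity principle of Sarnak and Xue \cite{SX}; for related work on classical Kloosterman sums see \cite{Sh}, \cite{Pa} and \cite{BP}. The lifting of frequencies to a large modulus in Lemma 8 is modelled on work of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT} and Walsh \cite{Wa}. The treatment of large values of a prime sum in Section 6 follows \cite{MR}.

Our argument gives no explicit rate of convergence, and we have not treated composite moduli. To prove \eqref{conj} for every prime remains open.

\section{Lemmas}

We write $f\lesssim h$ for $|f|\le Q^{o(1)}h$, and call a quantity negligible if it is $O_A(Q^{-A})$ for all $A$. We fix a smooth even $W$ with $1_{[-2,2]}\le W\le1_{[-3,3]}$. Gauss sums are written $\mathfrak g(\chi)$, Ramanujan sums $r_c(m)$, and $S_a(\alpha)=\sum_ma_me(m\alpha)$. Fractions $j/c$ are reduced.

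We use freely the additive, multiplicative and hybrid large sieve inequalities \cite[Chapter 7]{IK}. In particular
\begin{equation}\label{LS}
\E_q\E_\chi\Big|\sum_{m\le Q^2}z_m\chi(m)\Big|^2\ll\LL\sum|z_m|^2.
\end{equation}
For $c,T\ge1$ and every $\nu>0$ we also have
\begin{equation}\label{Lbounds}
\begin{gathered}
L(\tfrac12+it,\psi)\ll(cT)^{1/6+\nu}\qquad(\psi\bmod c,\ |t|\le T),\\
\sum_{\psi\bmod c}\int_{-T}^T|L(\tfrac12+it,\psi)|^4dt\ll(cT)^{1+\nu},\qquad
\sum_{\psi\bmod c}\int_{-T}^T|L(\tfrac12+it,\psi)|^{12}dt\ll c^{3+\nu}T^{2+\nu}.
\end{gathered}
\end{equation}
For these see Petrow and Young \cite{PY}, Montgomery \cite[Theorem 10.1]{Mo} and Meurman \cite{Me} respectively.

A \emph{block} of length $M=M_1M_2M_3\le Q^2$, where $M_i\ge\frac12$, is a sequence
\[
a_m=\frac1{\sqrt m}\sum_{m_1m_2m_3=m}\Phi\Big(\frac{m_1}{M_1},\frac{m_2}{M_2},\frac{m_3}{M_3}\Big),
\]
where $\Phi$ is supported in $[1,2]^3$ and each of its derivatives is $O(1)$. Thus $\|a\|_2\lesssim1$.

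\begin{lemma}
Let $\mathcal R=\{(x,n):|n|\le A,\ |n\alpha-x|\le B\}$. Let $(j,c)$, with $c\ge0$, be a shortest non-zero integer vector for the norm with unit ball $\mathcal R$, and let $\lambda$ be its norm. Call $\{(x,n)\in\mathbb Z^2:xc-jn=k\}$ the $k$-th row. Then $\lambda\le(AB)^{-1/2}$, only rows with $|k|\le2AB\lambda$ meet $\mathcal R$, and each does so in a progression of step $(j,c)$ with at most $1+2/\lambda$ terms.
\end{lemma}

\begin{proof}
The first claim is Minkowski's theorem. The second follows from $k=(x-n\alpha)c-(j-c\alpha)n$, and the third holds because $(j,c)$ is primitive.
\end{proof}

\begin{lemma}
Let $a$ be a block. Then either $S_a(\alpha)\lesssim M_1M_2/\sqrt M$, or there is a fraction $j/c$ with $\alpha-j/c\lesssim1/M$ and $S_a(\alpha)\lesssim\sqrt M/c$.
\end{lemma}

\begin{proof}
By Poisson summation in $m_3$, and apart from a negligible error, $S_a(\alpha)$ is $\lesssim M_3/\sqrt M$ times the number of $(x,n)$ with $n\asymp M_1M_2$ and $n\alpha-x\lesssim1/M_3$. In Lemma 1 the non-zero rows contain $\lesssim M_1M_2/M_3$ such points. The zero row contains $O(M_1M_2/c)$, and none unless $\alpha-j/c\lesssim1/M$.
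\end{proof}

We next describe $S_a$ near a fraction. For $\mathbf s\in(i\mathbb R)^3$ put $d_{\mathbf s}(m)=\sum_{m_1m_2m_3=m}\prod m_i^{-s_i}$ and $\Lambda=1+|\mathbf s|\LL$. Define
\[
\sum_m\frac{d_{\mathbf s}(m)r_c(m)}{m^z}=H_c(z)\prod_i\zeta(z+s_i),\qquad
\rho_c(y)=\frac1{2\pi i\,\phi(c)}\oint H_c(z)\prod_i\zeta(z+s_i)\,y^{z-1}dz,
\]
where the contour encloses the three poles. The function $H_c$ is multiplicative in $c$, with
\[
H_{p^k}=p^{k(1-z)}f_k-p^{(k-1)(1-z)}f_{k-1},\qquad
f_k=\prod_i(1-p^{-z-s_i})\sum_{l\ge0}d_{\mathbf s}(p^{k+l})p^{-lz}.
\]
Take the contour to be a rectangle at distance $1/\LL$ from the segment joining the poles. On it, for $p^k\le Q^2$, we have $H_{p^k}\ll k^2$ and $|H_p|\le2+O(1/p+\min(1,\Lambda\ell(p)))$. So for $c\le Q^2$ and $1/Q\le y\le Q^3$,
\begin{equation}\label{rho}
y^k\rho_c^{(k)}(y)\ll_k\Lambda^{O_k(1)}\LL^2\frac{\xi(c)}{\phi(c)},\quad\text{where}\quad
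\xi(c)\lesssim1,\quad\sum_{c\le Q}\frac{\xi(c)^2}{\phi(c)}\ll\Lambda^{O(1)}\LL^4.
\end{equation}
If $a_m=d_{\mathbf s}(m)m^{-1/2}U(m)$, with $U$ smooth and compactly supported in $(0,\infty)$, we put
\[
S_c^\sharp(\theta)=\int\rho_c(y)U(y)e(y\theta)\frac{dy}{\sqrt y},\qquad
S^\flat_\psi(\theta)=\sum_{j\bmod c}\psi(j)\big(S_a(j/c+\theta)-S_c^\sharp(\theta)\big)\quad(\psi\bmod c).
\]
By Mellin inversion, a block is an integral over $\mathbf s$, with a rapidly decaying weight, of such sequences with $U(y)=U_1(y/M)$ and $U_1$ fixed. We extend the definitions to blocks by linearity.

\begin{lemma}
Let $a$ be a block of length $M$, let $c\le Q^2$, $Q^{-3}\le\Delta\le1$ and $T=1+M\Delta$. Then:
\begin{enumerate}
\item[(i)] $S_c^\sharp(\theta)\lesssim\sqrt M/c$, and it is negligible unless $\theta\lesssim1/M$;
\item[(ii)] $S_a(j/c+\theta)-S^\sharp_c(\theta)\lesssim\sqrt c$ for $\theta\lesssim1/M$;
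\item[(iii)] $\int_0^\infty S_\psi^\flat(\pm\theta)W(\theta/\Delta)\theta^{-1/2+it}d\theta\lesssim c\sqrt\Delta$ for all real $t$;
\item[(iv)] $\sum_j^*\int_{|\theta|\le\Delta}|S_a(j/c+\theta)-S^\sharp_c(\theta)|^2d\theta\lesssim c\Delta(cT)^{1/3}$;
\item[(v)] $\int_{|\theta|\le\Delta}|S^\flat_\psi(\theta)|^2d\theta\lesssim cr^2T^{5/4}/M$ if $\psi$ has conductor $r$.
\end{enumerate}
The same holds for $a_m=d_{\mathbf s}(m)m^{-1/2}U_1(m/M)$, with constants polynomial in $|\mathbf s|$.
\end{lemma}

\begin{proof}
It is enough to prove the last statement. Part (i) follows from \eqref{rho} by partial integration. If $\psi$ is induced by the primitive character $\psi^*\bmod r$, then
\[
\sum_j\psi(j)e(jm/c)=\mathfrak g(\psi^*)\sum_{d\mid(m,c/r)}d\,\overline{\psi^*}(m/d)\psi^*(c/rd)\mu(c/rd).
\]
The Dirichlet series $\mathcal Z(z)$ of $d_{\mathbf s}(m)$ times this sum is therefore $\prod_iL(z+s_i,\overline{\psi^*})$ times a Dirichlet polynomial, which is $\lesssim\sqrt r\sqrt{c/r}=\sqrt c$ on $\operatorname{Re}z=\frac12$. Moving to this line, and noting that the residues give the term $S_c^\sharp$, we find
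\[
S^\flat_\psi(\theta)=\frac1{2\pi}\int\mathcal Z(\tfrac12+iv)\int U_1(y/M)e(y\theta)y^{iv-1}dy\,dv.
\]
Part (ii) follows by orthogonality and the fourth moment bound.

In the integral of (iii), substitute $u=y\theta$. The weight attached to $\mathcal Z(\frac12+iv)$ becomes
\[
\int U_1(y/M)y^{i(v-t)-3/2}J(y)\,dy,\qquad J(y)=\int_0^\infty W(u/y\Delta)e(\pm u)u^{-1/2+it}du.
\]
The first and second derivative tests on dyadic ranges give $y^kJ^{(k)}(y)\lesssim\min(1,\sqrt{M\Delta})$. Partial integration shows that $J$ is negligible, with rapid decay in $t$, unless $t\lesssim T$. For such $t$, partial integration in $y$ bounds the square of the integral in (iii) by
\[
\lesssim\frac{c\Delta}T\int|L(\tfrac12+iv,\overline{\psi^*})|^6(1+|v-t|)^{-10}dv.
\]
The Weyl bound in \eqref{Lbounds} gives (iii). For (iv) and (v) we integrate over $t$ and apply Plancherel's theorem. Then (iv) follows from the Weyl bound and the fourth moment, and (v) by interpolating between the fourth and twelfth moments.
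\end{proof}

The next Lemma removes the factor $\LL$ from \eqref{LS} for divisor functions.

\begin{lemma}
Let $h$ be smooth, with $|h|\le1$, and supported in an interval $J\subset[-2,\frac85]$. Then, with an absolute constant in the first term,
\[
\E_q\E_\chi\Big|\sum_m\frac{d_{\mathbf s}(m)\chi(m)}{\sqrt m}h(\ell(m))\Big|^2\ll|J|\LL^9+O_h(\Lambda^{O(1)}\LL^{17/2}).
\]
\end{lemma}

\begin{proof}
Let $S$ be the corresponding exponential sum, $X=Q^{5/3}$ and $K=Q^2/X$. Let $\nu(\alpha)$ count the fractions $x/q$, $q\nmid x$, within $1/X$ of $\alpha$. Passing to additive characters and using Sobolev's inequality, we bound the left side by
\[
\frac\LL K\int_0^1\big(|S|^2+X^{-2}|S'|^2\big)\nu\,d\alpha.
\]
Apply Lemma 1 with $A=2Q$ and $B=2Q/X$, so that $1\le c<Q$ and $1/\lambda\ge Q^{1/6}$. The zero row contributes at most $1$ to $\nu$. Any other row contributes nothing unless $(k,c)=1$, and then contributes $\ll c/(\phi(c)\lambda\LL)$ by the Brun--Titchmarsh inequality. If $8K\lambda\ge\LL$, the upper bound sieve shows that there are $\ll K\lambda\phi(c)/c$ such $k$. Hence $\nu\ll K/\LL$ unless $1\le8K\lambda\le\LL$, and $\nu\ll K(\log\LL)/\LL$ always.

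The term with $S'$ is therefore $O(1)$, and $\int|S|^2\ll|J|\LL^9+\LL^8$. It remains to bound $\int|S|^2$ over the exceptional $\alpha=j/c+\theta$. These satisfy
\[
1\ll cQ(|\theta|+1/X)\ll\LL,
\]
so that $c\lesssim Q^{2/3}$. We apply Lemma 3(iv), with $\Delta\asymp\LL/(cQ)$, to the dyadic pieces of $S$. This replaces $S$ by $S^\sharp_c$ with an error whose mean square is $\lesssim Q^{2/3-1+2/9}$. By \eqref{rho} and partial integration,
\begin{equation}\label{sharp}
|S_c^\sharp(\theta)|+|\theta S_c^{\sharp\prime}(\theta)|\ll_h\Lambda^{O(1)}\LL^2\frac{\xi(c)}{\phi(c)}(|\theta|+1/X)^{-1/2}.
\end{equation}
So the integral of $|S^\sharp_c|^2$ over the exceptional set is $\ll_h\Lambda^{O(1)}\LL^8\log\LL$, which suffices.
\end{proof}

Suppose that $a_m\lesssim M^{-1/2}$ and $b_n\lesssim N^{-1/2}$ are supported on $m\asymp M$ and $n\asymp N$. Parseval's identity on $(\mathbb Z/q\mathbb Z)^\times$ gives
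\begin{equation}\label{convert}
\E_\chi\sum_{m,n}a_mb_n\cbar(m)\chi(\mp n)=\frac1q\sum_{x=1}^{q-1}S_a\Big(\frac xq\Big)S_b\Big(\pm\frac xq\Big)+O\big(Q^{o(1)-2}\sqrt{MN}\big),
\end{equation}
the error coming from the principal character. For arbitrary weights $|w(q)|\le1$ we accordingly put
\[
\mathcal Q(G,F)=Q^{-2}\sum_qw(q)\sum_{x=1}^{q-1}G(x/q)F(x/q).
\]
All our bounds are uniform in $w$. Fix a smooth $\Omega$ supported in $[\frac14,20]$ and equal to $1$ on $[\frac12,10]$. For $1\le X\le Q^2$ define
\begin{equation}\label{tau}
\tau_X(\alpha)=\frac1{Q^2}\sum_h\Omega\Big(\frac hX\Big)e(-h\alpha)\sum_qw(q)r_q(h)
=\frac X{Q^2}\sum_qw(q)\sum_{\substack{x\in\mathbb Z\\q\nmid x}}\widehat\Omega\Big(X\Big(\alpha-\frac xq\Big)\Big).
\end{equation}
If the frequencies of $GF$ lie in $[X/2,10X]$, then $\mathcal Q(G,F)=\int_0^1GF\tau_X$. The fractions $x/q$ are $1/(4Q^2)$-spaced, and $\sum_q|r_q(h)|\ll Q$ for $0<|h|\le Q^3$. Hence
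\begin{equation}\label{taubounds}
\tau_X\ll1,\qquad X\partial_X\tau_X\ll1,\qquad\|\tau_X\|_2\ll\sqrt X/Q.
\end{equation}

\begin{lemma}
Let $\eps>0$, and let $a,b$ be blocks of lengths $M\le Q^{2-\eps}$ and $N\le MQ^{-\eps}$. If $MN\le Q^{2-\eps}$ or $M_1M_2\le Q^{1-\eps}$, then $\mathcal Q(S_a,S_b(\pm\,\cdot))\lesssim Q^{-\eps/4}$.
\end{lemma}

\begin{proof}
In the first case use $S_b\lesssim\sqrt N$, Cauchy's inequality and \eqref{taubounds}. In the second, Lemma 2 gives $S_a\lesssim Q^{1-\eps/4}/\sqrt M$, which suffices in the same way, except within $Q^{o(1)}/M$ of fractions with $c\le Q^{\eps/4-1}M$. By the large sieve, the integral of $|S_b|^2$ over that set is $\lesssim Q^{\eps/2-2}M+N/M\ll Q^{-\eps/2}$. There we use $\tau_M\ll1$.
\end{proof}

For the last Lemma of this section we need a theorem of Adolphson and Sperber \cite{AS} and Denef and Loeser \cite{DL}. Let $f$ be a Laurent polynomial in $n$ variables over $\mathbb F_q$, and suppose that the convex hull $\Gamma$ of its exponents and the origin has dimension $n$. Suppose that, for each face of $\Gamma$ not containing the origin, the part of $f$ supported on that face has no critical point in $(\overline{\mathbb F}_q^\times)^n$. Then the sum of $e(f/q)$ over $(\mathbb F_q^\times)^n$ is at most $n!\operatorname{vol}(\Gamma)q^{n/2}$ in size.

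\begin{lemma}
If $a$ and $b$ are any sequences supported in $[1,q^{1-\eps}]$, then for every $A$
\[
\E_\chi\overline\omega_\chi^3\sum_{m,n}a_mb_n\chi(mn)\ll_{\eps,A}(\log q)^{-A}\|a\|_2\|b\|_2.
\]
\end{lemma}

\begin{proof}
Let $\|a\|_2=\|b\|_2=1$. For $c\in\mathbb F_q^\times$ let $K_c$ be the matrix on $\mathbb F_q^\times$ with entries
\[
q^{-3/2}\sum_{y,z\ne0}e\Big(\frac{y+z+cmn\overline{yz}}q\Big)=\frac1{q-1}\sum_{\chi\bmod q}\Big(\frac{\mathfrak g(\cbar)}{\sqrt q}\Big)^3\chi(cmn).
\]
It has norm $1$, and differs from a unitary matrix $U$ by a matrix of rank one. Separating even and odd characters, we see that it suffices to bound $a^{\mathsf t}K_{\pm1}b$.

Let $H=[q^{\eps/2}]$, $l=\lceil3/\eps\rceil$, $T=\operatorname{diag}(e(n/q))$ and $\Pi=H^{-1}\sum_{h=1}^HT^h$. We claim that $\Pi K_c\Pi$ has Schatten $2l$-norm $O_\eps(1)$. The $2l$-th power of that norm is the expectation of
\begin{equation}\label{word}
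\operatorname{tr}\big(T^{h_1}K_cT^{h_2}K_c^*\cdots T^{h_{2l-1}}K_cT^{h_{2l}}K_c^*\big),
\end{equation}
where the $h_i\in(-H,H)$ are independent and take each value with probability at most $1/H$.

If no $h_i$ vanishes modulo $q$, then \eqref{word} is $q^{-3l}$ times the exponential sum attached to
\[
f=\sum_{i\bmod2l}\Big(h_ix_i+(-1)^{i+1}\Big(y_i+z_i+\frac{cx_ix_{i+1}}{y_iz_i}\Big)\Big).
\]
A face avoiding the origin consists of the monomials of weight $1$, for some linear weight which is at most $1$ on every monomial. At a critical point, the derivatives in $y_i$ and $z_i$ show that the face contains all or none of the last three monomials with index $i$. If it contained all three, their product $x_ix_{i+1}$ would have weight $3$, which is impossible. So the face contains only terms $h_ix_i$, and has no critical point. Thus \eqref{word} is $O_l(1)$ in this case.

In general, exchanging $K_c$ and $U$ changes such a trace by $O_l(1)$. With $U$ in place, we may repeatedly delete a zero exponent and merge its two neighbours. We end with a word of the kind just treated, or with a conjugate of $T^h$ with $q\nmid h$, whose trace is $-1$, or with the identity. The last outcome requires the $h_i$ to sum to zero over $l$ disjoint non-empty sets of indices. It therefore has probability $O_l(H^{-l})=O_l(1/q)$, and the claim follows.

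Let $k=[(\log q)^{1/3}]$, and form as many disjoint sets of $k$ primes below $\exp(\sqrt{\log q})$ as possible. An integer below $q$ has $O(\log q)$ prime factors. Hence for one of these sets, with product $R\le q^{\eps/4}$, the parts of $a$ and $b$ not coprime to $R$ have norm $\ll\exp(-\frac14\sqrt{\log q})$. Discard these parts. For $d\mid R$ the dilates $a(\cdot/d)$ now have disjoint supports, as do the dilates $b(\cdot/(R/d))$, and
\[
a(\cdot/d)^{\mathsf t}K_{\pm\overline R}\,b(\cdot/(R/d))=a^{\mathsf t}K_{\pm1}b.
\]
On these supports $\Pi=1+O(q^{-\eps/4})$. The Schatten bound, applied to these $2^k$ pairs of vectors, gives $a^{\mathsf t}K_{\pm1}b\ll2^{-k/(2l)}$.
\end{proof}

\section{Proof of Proposition 1}

On $[0,\infty)$ write $g=h_1+h_0+h_2$, with smooth non-negative functions supported in $[-1,1-\eps]$, $[1-2\eps,1+2\eps]$ and $[1+\eps,\frac32-\eps]$ respectively. Let $B=B_1+B_0+B_2$ accordingly. By Lemma 4, the terms involving $B_0$ contribute $O(\sqrt\eps\LL^9)$. The blocks making up $B_2$ can be ordered so that $M_1M_2\le M^{2/3}$, so \eqref{convert} and Lemma 5 give $\E_q|\E_\chi B_1\overline B_2|=o(1)$. Orthogonality gives $\E_\chi|B_1|^2=\mathcal D(h_1)+o(1)$, where
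\[
\mathcal D(h)=\sum_m\frac{d_3(m)^2}mh(\ell(m))^2=(a_3+o(1))\LL^9\int_0^\infty h(x)^2\frac{x^8}{8!}dx.
\]

Let $S$ be the exponential sum attached to $B_2$, and put
\[
S^\sharp(\alpha)=\sum_{c\le\sqrt Q}\ \sum_{j\in\mathbb Z,\,(j,c)=1}S_c^\sharp(\alpha-j/c).
\]
Both are trigonometric polynomials of degree at most $H=Q^{3/2-\eps}$ and of norm $\lesssim1$. At any $\alpha$, at most one term of $S^\sharp$ is not negligible. For a dyadic piece of length $M$ the two polynomials differ by $\lesssim M^{1/6}$. This follows from Lemma 3(ii) near fractions with $c\le M^{1/3}$, and from Lemmas 2 and 3(i) elsewhere. So $S-S^\sharp\lesssim H^{1/6}$.

Let $\delta_h$ be the Fourier coefficients of $|S|^2-|S^\sharp|^2$. Then
\[
\sum_q\frac1q\Big|\sum_{x=1}^{q-1}(|S|^2-|S^\sharp|^2)\Big(\frac xq\Big)-q\delta_0\Big|\ll\sum_{|h|\le H}|\delta_h|\lesssim H^{1/2+1/6}=Q^{1-2\eps/3}.
\]
By \eqref{convert}, and up to an error whose absolute mean over $q$ is $o(1)$, we obtain
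\begin{equation}\label{B2}
\E_\chi|B_2|^2=\mathcal D(h_2)-\sum_{c\le\sqrt Q}\bigg(\phi(c)\int_{\mathbb R}|S_c^\sharp(\theta)|^2d\theta-\frac1q\sum_{\substack{k\ne0\\(k,c)=1}}\Big|S_c^\sharp\Big(\frac k{cq}\Big)\Big|^2\bigg).
\end{equation}

Put $A_c=\LL^4\xi(c)^2/\phi(c)^2$. We detect $(k,c)=1$ by a sum over $d\mid c$. By \eqref{sharp}, the non-zero multiples of $d$ contribute
\[
\frac cd\Big(\int_{|\theta|\ge1/(cQ)}|S_c^\sharp|^2d\theta+O(A_c\log2d)\Big).
\]
So the bracket in \eqref{B2} is $\phi(c)\int_{|\theta|\le1/(cQ)}|S_c^\sharp|^2d\theta+O(\phi(c)A_c(\log\LL)^3)$. Now split the integral defining $S_c^\sharp$ smoothly at $y=cQ$. The lower part is $\ll\sqrt{A_ccQ}$, and the upper part is $\ll\sqrt{A_c/|\theta|}\min(1,1/(cQ|\theta|))$. By Plancherel's theorem,
\[
\int_{|\theta|\le1/(cQ)}|S_c^\sharp|^2d\theta=\int_{y\ge cQ}\rho_c(y)^2h_2(\ell(y))^2\frac{dy}y+O(A_c).
\]
By \eqref{rho}, the sum over $c$ in \eqref{B2} therefore equals
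\begin{equation}\label{gaps}
\int h_2(\ell(y))^2\sum_{c\le y/Q}\phi(c)\rho_c(y)^2\,\frac{dy}y+o(\LL^9).
\end{equation}

For small $u$ and $v$, the Euler product gives
\[
\sum_c\frac{H_c(1+u)H_c(1+v)}{\phi(c)c^z}=\frac{\zeta(1+z+u+v)^9\zeta(1+z)}{\zeta(1+z+u)^3\zeta(1+z+v)^3}\mathcal A(u,v,z),
\]
with $\mathcal A$ holomorphic and bounded in $\operatorname{Re}z>-\frac14$. On $\mathbb Z_p$, the function $m\mapsto(1-1/p)^2d_3(p^{v_p(m)})$ has Fourier coefficient $H_{p^k}(1)/\phi(p^k)$ at each frequency of order $p^k$. Parseval's identity gives
\[
\sum_{k\ge0}\frac{H_{p^k}(1)^2}{\phi(p^k)}=\Big(1-\frac1p\Big)^5\sum_{k\ge0}\frac{d_3(p^k)^2}{p^k}=1+\frac4p+\frac1{p^2},
\]
so $\mathcal A(0,0,0)=a_3$.

Let $y=Q^{1+t}$ with $\eps\le t\le\frac12$. We apply Perron's formula and the classical zero-free region, with $|u|=|v|=1/\LL$. After replacing $z$ by $z-u-v$ and rescaling by $\LL$, we find that the inner sum in \eqref{gaps} is $(a_3\kappa(t)+o(1))\LL^8$, where
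\[
\kappa(t)=\operatorname*{Res}_{u=v=0}\frac{e^{u+v}}{u^3v^3}\,\frac1{2\pi i}\oint_{|z|=3}\frac{(z-u)^3(z-v)^3}{z^9(z-u-v)^2}e^{tz}dz.
\]
Modulo $U^3$ and $V^3$ we have $(1-U)^3(1-V)^3(1-U-V)^{-2}=1-U-V+3UV+3U^2V^2$. Hence
\[
\kappa(t)=\frac{t^4}{4\cdot4!}-\frac{t^5}{5!}+\frac{3t^6}{6!}+\frac{3t^8}{8!}.
\]
Finally $h_1^2+h_2^2=1$ on $[0,\frac32]$ outside a set of measure $O(\eps)$, and
\[
\int_0^{3/2}\frac{x^8}{8!}dx-\int_0^{1/2}\kappa(t)\,dt=\frac{19683-8931}{512\cdot9!}=\frac{21}{9!}.
\]
Proposition 1 follows.

\section{Proof of Proposition 2}

If $\chi(-1)=(-1)^{\mathfrak a}$ with $\mathfrak a\in\{0,1\}$, the functional equation is
\begin{equation}\label{FE}
L(\tfrac12+s,\chi)=\omega_\chi q^{-s}\gamma(s)L(\tfrac12-s,\cbar),\qquad
\gamma(s)=\pi^s\frac{\Gamma(\frac14+\frac{\mathfrak a-s}2)}{\Gamma(\frac14+\frac{\mathfrak a+s}2)}.
\end{equation}
Put $G(s)=-\int g'(x)Q^{sx}dx$, so that $\overline{B(\chi)}=\frac1{2\pi i}\int_{(2)}L(\frac12+s,\cbar)^3G(s)\,ds/s$. We move to $\operatorname{Re}s=-2$ and apply \eqref{FE}. This gives
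\[
C(\chi)=\sum_m\frac{d_3(m)\chi(m)}{\sqrt m}\,\frac1{2\pi i}\int_{(2)}\gamma(-s)^3\Big(\frac qQ\Big)^{3s}\Big(\frac{Q^3}m\Big)^sG(-s)\frac{ds}s-B(\chi).
\]
Moving the contour to the right shows that the terms $m>Q^{8/5}$ are negligible.

If $\gamma(-s)^3(q/Q)^{3s}$ is replaced by $1$, we obtain the sum in Lemma 4 with $\mathbf s=0$ and $h(x)=1-g(3-x)-g(x)$. This function is supported in an interval of length $4\eps$, so the mean square of that sum is $O(\eps\LL^9)$.

In the remainder there is no pole at $s=0$, and we move to $\operatorname{Re}s=0$. There $(\gamma(-s)^3(q/Q)^{3s}-1)/s$ is bounded, and $\int|G(-s)||ds|\ll_g1/\LL$. By Minkowski's inequality and \eqref{LS}, the remainder has mean square $O_g(\LL^8)$. This proves Proposition 2.

\section{Proof of Proposition 3}

We use the following result, which is proved in the next section.

\begin{proposition}
Let $\eps>0$ and $\eta=\eps/1000$, and let $\delta>0$ be sufficiently small in terms of $\eps$. Put $P=Q^\eta$ and $Z=Q^\delta$, and let $\PP$ be the set of primes in $[P,P+PZ^{-3}]$. Let $a,b$ be blocks whose lengths satisfy $M\le Q^{2-\eps}$ and $Q^\eps\le M/N\le Q^{4/3-\eps}$. If $b^{(p)}$ is the restriction of $b$ to integers prime to $p$, then
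\[
\sum_{p\in\PP}\mathcal Q\big(S_a(p\,\cdot),S_{b^{(p)}}(\pm\,\cdot)\big)\lesssim\sqrt P\,Z^{-7/2}.
\]
\end{proposition}

Note that $|\PP|\asymp P/(Z^3\LL)$, by the prime number theorem in short intervals.

Let $V$ have Mellin transform $e^{s^2}\cos\pi s$, and let $V_{\mathfrak a}$ have Mellin transform $e^{s^2}\cos(\pi s)\gamma(-s)$. Both transforms are entire, so $V$ and $V_{\mathfrak a}$ decay faster than any power at $0$ and at $\infty$. Also $\int V(y)\,dy/y=1$. By \eqref{FE},
\begin{equation}\label{dual}
D(x,\chi):=\sum_n\frac{\chi(n)}{\sqrt n}V\Big(\frac n{Q^x}\Big)=\omega_\chi\sum_n\frac{\cbar(n)}{\sqrt n}V_{\mathfrak a}\Big(\frac{nQ^x}q\Big).
\end{equation}
For $x\in\mathbb R^6$ write $x_I=\sum_{i\in I}x_i$ and $s(x)=x_1+\dots+x_6$. For $|w(q)|\le1$ put
\[
E(x)=\E_q\,w(q)\,\E_\chi\overline\omega_\chi^3\prod_{i=1}^6D(x_i,\chi).
\]
Let $I$ be a set of three indices. Applying \eqref{dual} to the factors in $I$ cancels the root number. We separate the two parities, and separate $q/Q$ from the weights by Mellin inversion. Then $E(x)$ becomes a rapidly convergent combination of averages of \eqref{convert}, for blocks of lengths
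\begin{equation}\label{lengths}
M=Q^{3-x_I+o(1)},\qquad N=Q^{s(x)-x_I+o(1)}.
\end{equation}

\medskip\noindent\textbf{Claim.} \emph{Suppose that $1\ge x_1\ge\dots\ge x_6\ge0$, $s(x)<3$ and $x_1+x_3+x_5\ne1$. Then $E=o(1)$, uniformly in $w$, on a fixed neighbourhood of $x$.}
\medskip

Say that $x$ splits if $x_J<1$ and $x_{J^c}<1$ for some set $J$. In that case Lemma 6 proves the Claim, since the two convolutions have norm $\LL^{O(1)}$. As $x_2+x_4+x_6\le x_1+x_3+x_5$, we may therefore assume that $x_1+x_3+x_5>1$.

Suppose first that $s(x)\le\frac53$. Then $x_5\le\frac13$, so $x_1+x_3>\frac23$, and $x$ splits whenever some $x_J$ lies in $(\frac23,1)$. If $x_1+x_2>1$ or $x_1+x_2+x_3>\frac43$, then Lemma 5 applies with $I=\{1,2,3\}$. If $x_1+x_3<1$, then $x$ splits. What remains is $x_1+x_2=x_1+x_3=1$ with $0<x_5\le x_2\le\frac13$. If $x_2<\frac13$, take $J=\{1\}$. If $x_2=\frac13$, then $x_5\le\frac16$, and we take $J=\{1,5\}$.

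Now suppose that $s(x)>\frac53$. Choose $\eps_1>0$ with $3\eps_1$ smaller than each of $x_1+x_3+x_5-1$, $3-s(x)$ and $s(x)-\frac53$. We use Proposition 4 with $\eps_1$ in place of $\eps$. Let $y\in\mathbb R^6$ be bounded, with $|s(y)-s(x)|\le\eps_1$, and call a triple $I$ admissible at $y$ if $y_I\ge1+2\eps_1$. The lengths \eqref{lengths} at $y$ then satisfy the hypotheses of Proposition 4.

Define $E_p(y)$ by inserting $\cbar(p)$ into $E(y)$, and dualize the factors in an admissible $I$. Proposition 4 and \eqref{convert} bound the terms with $p\nmid n$. By inclusion--exclusion and \eqref{LS}, the terms with $p\mid n$ give
\[
p^{-1/2}\sum_{j\notin I}E(y-\ell(p)e_j)+O(Q^{o(1)}/p),
\]
where $e_1,\dots,e_6$ is the standard basis. By \eqref{LS}, the partial derivatives of $E$ are $\lesssim1$ at these points. Hence
\begin{equation}\label{key}
\frac{\sqrt P}{|\PP|}\sum_{p\in\PP}E_p(y)=\sum_{j\notin I}E(y-\eta e_j)+O(Z^{-1/3}).
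\end{equation}
The left side does not depend on $I$. So if $\{k,l,i\}$ and $\{k,l,j\}$ are both admissible, subtraction gives
\[
E(y-\eta e_i)=E(y-\eta e_j)+O(Z^{-1/3}).
\]

Start from any point sufficiently near $x$. Using the triples $\{1,3,2\}$ and $\{1,3,4\}$, we move by $\eta(e_2-e_4)$. Using $\{1,2,3\}$ and $\{1,2,5\}$, we then move by $\eta(e_3-e_5)$. At $x$ each of these triples has sum at least $x_1+x_3+x_5$, and the two moves together decrease none of these sums. So the moves can be repeated. After $O(1/\eta)$ repetitions the fifth coordinate is below $-1$, and there $E$ is negligible. Thus $E\ll Z^{-1/3}$ near $x$, and the Claim is proved.

\medskip
We now deduce Proposition 3. If $h$ is as in Lemma 4, $u\in\mathbb R^3$ and $\mathbf s=-iu/\LL$, then
\begin{equation}\label{smooth}
\LL^3\int h(x_1+x_2+x_3)e^{iu\cdot x}\prod_{i=1}^3D(x_i,\chi)\,dx=\sum_m\frac{\chi(m)}{\sqrt m}\big(d_{\mathbf s}(m)h(\ell(m))+z_m\big).
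\end{equation}
Here $z_m\ll_h(1+|u|)d_3(m)/\LL$ is independent of $q$ and $\chi$, and the terms $m>Q^2$ are negligible. By \eqref{LS}, the part involving $z_m$ has mean square $\ll_h(1+|u|)^2\LL^8$.

Cut $g$ off smoothly on $[-2,-1]$, which does not change $B$. By \eqref{smooth} with $u=0$ and Lemma 4, it is enough to prove, uniformly in $w$, that
\[
\LL^6\int\Psi(x)E(x)\,dx=o(\LL^9),\qquad\Psi(x)=g(x_1+x_2+x_3)g(x_4+x_5+x_6).
\]
For a small $\eps_2>0$ and each triple $I$ put $\vartheta_I(x)=W((x_I-1)/\eps_2)W(3x_{I^c}-\frac32)$. Order the triples, and insert
\[
1=\prod_I(1-\vartheta_I)+\sum_I\vartheta_I\prod_{J<I}(1-\vartheta_J).
\]

By \eqref{dual}, $E$ is negligible and rapidly decaying outside any fixed neighbourhood of $[0,1]^6$. The function $E$ is symmetric, and after reordering, the Claim applies at every point of $[0,1]^6$ in the support of $\Psi\prod(1-\vartheta_I)$. By compactness the first product contributes $o(\LL^6)$.

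In each remaining term, $\Psi\prod_{J<I}(1-\vartheta_J)$ is the Fourier transform of a measure with finite moments, whose total variation is $O_g(1)$ independently of $\eps_2$. For each frequency the integral factors into two sums of the form \eqref{smooth}, one of which has $h$ supported in an interval of length $6\eps_2$. Cauchy's inequality and Lemma 4 bound the term by $O_g((\sqrt{\eps_2}+o(1))\LL^9)$. Since $\eps_2$ is arbitrary, Proposition 3 follows.

\section{Proof of Proposition 4}

In this section $p$ and $p'$ lie in $\PP$. The exponent in $Z^{O(1)}$ may depend on $\eps$ but not on $\delta$, so we may assume that any such factor is below $P^{1/10}$. Put
\[
X=PM,\quad K=Q^2/M\ge P^{1000},\quad G=S_a,\quad F=S_b(\pm\,\cdot),\quad
\sigma(\alpha,p)=\tau_X(\alpha)-\tau_M(p\alpha).
\]
Write the part of $F$ with $p\mid n$ as $F_p(p\alpha)$. Multiplication by $p$ permutes the fractions $x/q$, so
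\[
\mathcal Q(G(p\,\cdot),F_p(p\,\cdot))=\mathcal Q(G,F_p)=\int_0^1GF_p\tau_M=\int_0^1F(\alpha)G(p\alpha)\tau_M(p\alpha)\,d\alpha.
\]
The sum to be estimated is therefore
\begin{equation}\label{Sigma}
\Sigma=\sum_p\int_0^1F(\alpha)G(p\alpha)\sigma(\alpha,p)\,d\alpha.
\end{equation}
We shall reduce $\Sigma$ to its part on a small union of sets
\[
\A(c,\Delta)=\{j/c+\theta:(j,c)=1,\ |\theta|\le\Delta\}\subset\mathbb R/\mathbb Z.
\]
On these sets, multiplication by $p$ is diagonalized by characters. We need three further Lemmas.

\begin{lemma}
For each real $\beta$ there are $\lesssim Z^4P$ pairs $(p,\ i\bmod p)$ with $|\sigma((\beta+i)/p,p)|\ge\frac12Z^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{taubounds}, $\tau_X=\tau_{pM}+O(Z^{-3})$. Replacing $px-iq$ by $x$ in \eqref{tau}, we get
\[
\sigma\Big(\frac{\beta+i}p,p\Big)=\frac1K\sum_qw(q)\sum_{q\nmid x}\big(p1_{p\mid x+iq}-1\big)\widehat\Omega\Big(M\Big(\beta-\frac xq\Big)\Big)+O(Z^{-3}).
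\]
Apply Lemma 1 at $\beta$, with $A=2Q$ and $B=Q^{1+o(1)}/M$, so that $1/\lambda\ge P^2$. The zero row contributes $O(P/K)$. For each $p$ we set aside the class $i$, if there is one, with $p\mid j+ic$.

Fix a row $k\ne0$, and index its points by consecutive integers $n$. If $p\nmid k$, the condition $p\mid x+iq$ places $n$ in one class modulo $p$, and different $i$ give different classes. By the large sieve, the squares of the row sums, added over these $p$ and all $i$, total $O(P\lambda^{-2})$. For the $O(1)$ primes $p\mid k$, the condition would force $p\mid q$, so it never holds, and the same bound is trivial.

There are $\lesssim K\lambda$ non-zero rows. By Minkowski's inequality, the squares of their joint contributions to $\sigma$ add up to $\lesssim P$, and the Lemma follows.
\end{proof}

Let $\mathbb T_X$ and $\mathbb T_M$ be the subgroups of $\mathbb R/\mathbb Z$ of orders $\lceil X\rceil$ and $\lceil M\rceil$. For $\alpha\in\mathbb T_X$ let $\pi_p\alpha$ be a nearest point of $\mathbb T_M$ to $p\alpha$.

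\begin{lemma}
Let $1\le D\le M/P$, and let $\mathcal A\subset\mathbb T_X$ and $\mathcal B\subset\mathbb T_M$ have at most $D$ elements each. Suppose that $\pi_p\alpha\in\mathcal B$ for at least $DPZ^{-14}$ pairs $(\alpha,p)\in\mathcal A\times\PP$. Then there are $c\ge1$ and $\Delta\ge1/X$ with
\[
|\mathcal A\cap\A(c,\Delta)|\ge Z^{-O(1)}c\Delta X.
\]
\end{lemma}

\begin{proof}
Call these pairs edges. A non-zero integer of size $Q^{O(1)}$ has $O(1)$ divisors in $\PP$. So, by Fej\'er's kernel and the large sieve,
\begin{align*}
\#\{(\alpha,\alpha',p):\|p\alpha-p\alpha'\|\le1/M\}&\ll\frac1M\sum_p\sum_{|h|\le M}\Big|\sum_{\alpha}e(hp\alpha)\Big|^2\ll DP,\\
\#\{(\beta,p,\beta',p'):\|p\beta-p'\beta'\|\le4P/M\}&\ll\frac PM\sum_{|h|\le M/P}\Big|\sum_{p,\beta}e(hp\beta)\Big|^2\ll DP^2,
\end{align*}
where $\alpha,\alpha'\in\mathcal A$ and $\beta,\beta'\in\mathcal B$. By the first bound and Cauchy's inequality, we may keep $\gg DPZ^{-28}$ edges in such a way that an edge is determined by $p$ and $\pi_p\alpha$.

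Call $(\beta,p)$ crowded if it has more than $PZ^{57}$ partners $(\beta',p')$ in the second count. There are $O(DPZ^{-57})$ crowded pairs. Hence there are $\gg DP^2Z^{-56}$ triples $(\alpha,p,p')$ such that $(\alpha,p)$ and $(\alpha,p')$ are edges and $(\pi_{p'}\alpha,p)$ is not crowded. Call these triples good.

\emph{Lifting to a large modulus.} Let $k=\lceil2/\eta\rceil$ and $n=8k$. To distinct primes $p_1,\dots,p_n\in\PP$ we attach a bipartite multigraph. An upper vertex is a point $\beta\in\mathcal B$ for which there are edges $(\alpha_i,p_i)$ with $\pi_{p_i}\alpha_i=\beta$ for every $i$. The $\alpha_i$ are then unique. If all the triples $(\alpha_i,p_i,p')$ are good, we join $\beta$, with the label $p'$, to the lower vertex $(\beta_1,\dots,\beta_n)$, where $\beta_i=\pi_{p'}\alpha_i$. At any vertex the labels are distinct.

Sum over all choices of $p_1,\dots,p_n$. There are at most $DP^n$ upper vertices. There are at most $DP(PZ^{57})^{n-1}$ lower vertices, because each $(\beta_i,p_i)$ is a partner of the uncrowded pair $(\beta_1,p_1)$. Grouping the good triples by $(\pi_p\alpha,p')$ and using convexity, we find $\gg DP^{n+1}Z^{-56n}$ joins. So for some choice of the primes the graph has average degree at least $PZ^{-O(1)}$. It then has a non-empty subgraph with minimum degree at least $PZ^{-O(1)}$, and we work in that subgraph.

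Put $H=p_1\cdots p_n$. By the Chinese remainder theorem, each upper vertex has a lift $u\in\mathbb R/H\mathbb Z$ with $u\equiv p_i\alpha_i+O(1/M)\pmod{p_i}$ for all $i$. Likewise each lower vertex has a lift $v$ with $v\equiv p_i\beta_i+O(P/M)\pmod{p_i}$. Along a join labelled $p'$, the integer nearest to $p'u-v$ is divisible by every $p_i$. Thus $p'u\equiv v+O(P/M)\pmod H$.

Consider walks of length $2k$, with distinct labels, starting from an upper vertex $u$. Let $r$ and $s$ be the products of the labels in odd and even positions. We obtain at least $P^{2k}Z^{-O(1)}$ coprime pairs $r,s\asymp P^k$, each with an end point $u'$ such that
\begin{equation}\label{walk}
ru\equiv su'+O(P^k/M)\pmod H.
\end{equation}

\emph{Finding the denominator.} There are at most $D\le Q^2$ end points, so two different pairs $(r,s)$ and $(r',s')$ share one. Then $(rs'-r's)u\equiv O(P^{2k})\pmod H$. Thus every upper vertex can be written as $u=H\varrho+\theta$, where $\varrho\in\mathbb Q/\mathbb Z$ has denominator $O(P^{2k})$ and $\theta\ll P^{2k}$. Since $H\ge P^{8k}$, the relation \eqref{walk} separates into
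\[
r\varrho=s\varrho',\qquad\theta'=r\theta/s+O(1/M).
\]
Start from a vertex at which the denominator $c_1$ of $\varrho$ is largest, and avoid the $O(1)$ labels dividing $c_1$. Then $\varrho'$ also has denominator $c_1$, and $\varrho'=r\overline s\varrho$.

Put $T=1+M|\theta|$. The end point determines $r\overline s$ modulo $c_1$, and determines $r/s$ to within $O(1/T)$. Two different fractions $r/s$ in the same class modulo $c_1$ differ by $\gg c_1P^{-2k}$. So each end point arises from $O(1+P^{2k}/(c_1T))$ pairs, whence $c_1T\le Z^{O(1)}D$.

Finally write $(H/p_1)\varrho=j/c$, so that $c\mid c_1$. The element $\alpha_1\in\mathcal A$ belonging to $u'$ is
\[
\frac{u'}{p_1}+O\Big(\frac1X\Big)=\frac{jr\overline s}c+\frac rs\,\frac\theta{p_1}+O\Big(\frac1X\Big).
\]
It lies in $\A(c,\Delta)$ for a suitable $\Delta\asymp T/X$. As $c\Delta<\frac12$, this element determines $r\overline s$ modulo $c$, and $r/s$ to within $O(1/T)$. It therefore arises from $O(P^{2k}/(cT))$ pairs, and so at least $Z^{-O(1)}cT$ different elements occur.
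\end{proof}

\begin{lemma}
Let $\Theta=P^2/N$ and $C_0=Q^{\eps/10}\sqrt{N/K}$. Then
\[
\sum_{c\le C_0}\frac{\sqrt N}c\int_{|\theta|\le\Theta}\Big|\sumstar_{j\bmod c}(G\tau_M)(j/c+\theta)\Big|\,d\theta\lesssim1.
\]
\end{lemma}

\begin{proof}
The arcs are disjoint, since $C_0^2\Theta=o(1)$. By Cauchy's inequality the range $|\theta|\le Q^{\eps/2}/M$ contributes $\lesssim(Q^{\eps/2}N/M)^{1/2}\le1$. In the remaining range $S^\sharp_c$ is negligible, and the inner sum may be replaced by
\[
\frac1{\phi(c)}\sum_{\psi\bmod c}S_\psi^\flat(\theta)t_\psi(\theta),\qquad t_\psi(\theta)=\sum_j\overline\psi(j)\tau_M(j/c+\theta).
\]
Let $R=Q^{\eps/20}$. For each $c$ there are at most $R^2$ characters of conductor at most $R$. For these we use $t_\psi\ll\phi(c)$, Cauchy's inequality and Lemma 3(v). Their total is
\[
\lesssim PR^3\Big(\frac{C_0(M\Theta)^{5/4}}M\Big)^{1/2}=P^{9/4}R^3\Big(Q^{\eps/10-1}\Big(\frac MN\Big)^{3/4}\Big)^{1/2}\le1,
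\]
because $M/N\le Q^{4/3-\eps}$.

For the other characters, let $c\in[C,2C]$ and $\pm\theta\in[\Delta,2\Delta]$. Since $N\Theta/R\le1$, Cauchy's inequality shows that it is enough to prove
\begin{equation}\label{large}
\sum_c\frac1{\phi(c)}\sum_{\operatorname{cond}\psi>R}\int|t_\psi(\theta)|^2d\theta\lesssim C^2\Delta\Big(\frac1K+\frac1R\Big).
\end{equation}
Putting $k=xc-jq$ in \eqref{tau}, we have, up to a negligible error,
\[
t_\psi(\theta)=\frac1K\sum_q\sum_{\pm k\asymp CQ\Delta}w(q)\psi(q)\overline\psi(-k)\widehat\Omega\Big(M\Big(\theta-\frac k{cq}\Big)\Big).
\]
Let $T=M\Delta\ge Q^{\eps/2}$ and $y=k/(cq)$. Up to a negligible error, the last factor is a Schwartz function of $T\log(y/\theta)$ which depends smoothly, with uniform bounds, on the parameter $\theta/\Delta$. Sobolev's inequality in that parameter, and Plancherel's theorem in $\log|\theta|$, give
\[
\int|t_\psi|^2d\theta\ll\frac1{K^2MT}\int\Big|\sum_q\overline{w(q)}\,\overline\psi(q)q^{it}\sum_k\overline\psi(k)|k|^{it}\Big|^2\frac{dt}{(1+|t|/T)^{10}}.
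\]
The Dirichlet polynomial here has length $O(CKT)$ and coefficients $\lesssim1$. Write $c=rd$, where $r$ is the conductor, so that $d\le2C/R$. For fixed $d$, the hybrid large sieve bounds the sum of these integrals over $r$ and $\psi$ by $\lesssim(C^2T/d^2+CKT)CKT$. Summing over $d$ gives \eqref{large}.
\end{proof}

We now estimate \eqref{Sigma}, beginning with the points where $\sigma$ is small. Divide $\mathbb R/\mathbb Z$ into cells whose left end points are the elements of $\mathbb T_X$, and identify each cell with that end point. Let $A_0$ be the union of the cells on which $|\sigma(\alpha,p)|\ge1/P$ for some $\alpha$ and $p$. By \eqref{taubounds} and the large sieve, $A_0$ has measure $O(P^4/K)$. Its complement contributes $\lesssim1$ to $\Sigma$, even with absolute values.

The de la Vall\'ee Poussin kernel is dominated by a sum of Fej\'er kernels. Hence $|G|\le G_1$ for a trigonometric polynomial $G_1$ of degree $O(M)$ and norm $\lesssim1$. After its constant term is removed, $\sum_pG_1(p\alpha)$ has norm $\lesssim|\PP|^{1/2}$, since each frequency arises from $O(1)$ primes. So the $(\alpha,p)$ with $\alpha\in A_0$ and $|\sigma|<Z^{-2}$ contribute, with absolute values,
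\[
\lesssim Z^{-2}\big(|\PP|^{1/2}+P\sqrt{P^4/K}\big)\lesssim\sqrt PZ^{-7/2}.
\]

Next call a pair consisting of a cell and a prime $p$ heavy if $|\sigma(\cdot,p)|\ge Z^{-2}$ somewhere on the cell. By Bernstein's inequality, $|\sigma|\ge\frac12Z^{-2}$ then holds on a proportion $\gg Z^{-2}$ of the cell. Integrating Lemma 7 over an interval of length $O(1/M)$, we see that each $\beta\in\mathbb T_M$ equals $\pi_p\alpha$ for $\lesssim Z^6P$ heavy pairs.

Sort the cells of $A_0$ into dyadic classes $\mathcal A$ according to the maximum of $|F|$ on the cell. Sort $\mathbb T_M$ into dyadic classes $\mathcal B$ according to the maximum of $|G|$ within distance $3/M$. Maxima below $Q^{-10}$ may be ignored, which leaves $O(\LL^2)$ pairs of classes. By the large sieve, the two maxima are $\lesssim\sqrt{X/|\mathcal A|}$ and $\lesssim\sqrt{M/|\mathcal B|}$. Therefore a set of $(\alpha,p)$ of total measure $Y/X$, belonging to the classes $\mathcal A$ and $\mathcal B$, contributes
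\begin{equation}\label{count}
\lesssim Y/\sqrt{P|\mathcal A||\mathcal B|}.
\end{equation}
For the heavy pairs $Y\lesssim P\min(|\mathcal A|,Z^6|\mathcal B|)$. So \eqref{count} is $\lesssim\sqrt PZ^{-4}$ unless $|\mathcal A|$ and $|\mathcal B|$ are within a factor $Z^{20}$ of each other.

In that case put $D=\max(|\mathcal A|,|\mathcal B|)$. Then $D\ll Z^{20}XP^4/K$, so $D\le M/P$. As long as $DPZ^{-14}$ heavy pairs remain, we apply Lemma 8 and remove from $\mathcal A$ the points of the set $\A(c,\Delta)$ that it provides. The heavy pairs left at the end contribute $\lesssim\sqrt PZ^{-4}$, and the sets removed satisfy
\begin{equation}\label{total}
\sum c\Delta\le Z^{O(1)}D/X.
\end{equation}

Let $\mathcal C$ be the set of all $c$ obtained in this way, from all pairs of classes, and let $\Delta_c$ be the largest $\Delta$ occurring with $c$. Then
\[
\sum_{c\in\mathcal C}10Pc\Delta_c\le\mu:=P^6/K.
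\]
Let $\mathcal O$ be the set of points lying in at least two of the sets $\A(c,10P\Delta_c)$. If $c\ne c'$, at most $4\Delta cc'$ pairs of fractions $j/c$, $j'/c'$ are within $2\Delta$ of each other. It follows that
\begin{equation}\label{overlap}
\operatorname{meas}(\A(c,\Delta)\cap\A(c',\Delta'))\ll c\Delta c'\Delta',\qquad\operatorname{meas}(\A(c,\Delta)\cap\mathcal O)\ll\mu c\Delta.
\end{equation}
For any $\Theta_c\le10P\Delta_c$, the Gram matrix of the functions $(c\Theta_c)^{-1/2}1_{\A(c,\Theta_c)\cap\mathcal O}$ therefore has norm $O(\mu)$. That is,
\begin{equation}\label{gram}
\sum_{c\in\mathcal C}\frac1{c\Theta_c}\Big(\int_{\A(c,\Theta_c)\cap\mathcal O}|f|\Big)^2\ll\mu\|f\|_2^2.
\end{equation}

Let $F^\circ$ and $G^\circ$ be $F$ and $G$ multiplied by $1-1_{\mathcal O}$, and put
\[
\Sigma'=\sum_{c\in\mathcal C}\sum_{p\nmid c}\sumstar_{j\bmod c}\int W\Big(\frac\theta{\Delta_c}\Big)F^\circ\Big(\frac jc+\theta\Big)G^\circ\Big(\frac{pj}c+p\theta\Big)\sigma\Big(\frac jc+\theta,p\Big)d\theta.
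\]
This is \eqref{Sigma} with a weight between $0$ and $1$ inserted. The cells removed with a set $\A(c,\Delta)$ lie in $\A(c,2\Delta)$. There the weight is $1$ unless $p\mid c$, $\alpha\in\mathcal O$ or $p\alpha\in\mathcal O$. For $p\nmid c$, multiplication by $p$ maps $\A(c,2\Delta)$ bijectively onto $\A(c,2p\Delta)$. So by \eqref{overlap} these exceptional $(\alpha,p)$ have total measure $\ll c\Delta(1+P\mu)\ll c\Delta$. By \eqref{count} and \eqref{total} they contribute $\lesssim1$. We have now shown that
\[
\Sigma-\Sigma'\lesssim\sqrt PZ^{-7/2}.
\]

To bound $\Sigma'$ we treat the two terms of $\sigma$ separately. Each gives a sum $\sum_c\mathcal T_c(f_c,g_c)$, where
\[
\mathcal T_c(f,g)=\sum_{p\nmid c}\sumstar_{j\bmod c}\int f(j,\theta)g(pj,p\theta)\,d\theta.
\]
Write $W_1=W(\theta/\Delta_c)$ and $W_2=W(\theta/(3P\Delta_c))$, and evaluate all other functions at $j/c+\theta$. Then
\[
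(f_c,g_c)=(W_1F^\circ\tau_X,\ W_2G^\circ)\quad\text{in the first sum},\qquad
(f_c,g_c)=(W_1F^\circ,\ W_2G^\circ\tau_M)\quad\text{in the second}.
\]
In both sums $\sum\|f_c\|^2\lesssim1$ and $\sum\|g_c\|^2\lesssim1$, and trivially $|\mathcal T_c(f,g)|\le\sqrt P\|f\|\|g\|$.

In the first sum we subtract from $g_c$ the function $g_c^\sharp=W_2S_c^\sharp$ belonging to $G$. By Lemma 3(i), $\|g_c^\sharp\|^2\lesssim1/c$. Put $C_1^2=X\sqrt\mu$. As $\Delta_c\ge1/X$, the sum of $1/c$ over $c\in\mathcal C$ with $c>C_1$ is at most $\sqrt\mu$. For $c\le C_1$ only $\theta\lesssim1/X$ matters, and by the large sieve the total mean square of the $f_c$ in that range is $\lesssim(C_1^2+N)/X$. So the $g_c^\sharp$ contribute $\lesssim\sqrt P(\mu^{1/4}+\sqrt{N/X})\le1$.

In the second sum we subtract from $f_c$ the function $f_c^\sharp=W_1S_c^\sharp$ belonging to $F$. Here $\|f_c^\sharp\|^2\lesssim N\Delta_c/c$, so the terms $c>C_0$ contribute $\lesssim\sqrt{P\mu N}/C_0\le1$. Put $\Theta_c=\min(\Theta,6P\Delta_c)$. By Lemma 3(i), the terms $c\le C_0$ contribute
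\[
\lesssim\sum_{c\in\mathcal C,\ c\le C_0}\frac{\sqrt N}c\int_{|\theta|\le\Theta_c}\Big|\sumstar_{j\bmod c}(G^\circ\tau_M)(j/c+\theta)\Big|\,d\theta.
\]
By \eqref{gram}, replacing $G^\circ$ by $G$ costs $\lesssim P\sqrt\mu$. Lemma 9 then bounds this by $\lesssim1$.

After these subtractions, one of the two functions in each sum has the form
\begin{equation}\label{k}
k_c=W_i\,(S-S_c^\sharp)-W_i\,S1_{\mathcal O},\qquad S=F\text{ or }G,
\end{equation}
and $\sum\|k_c\|^2\lesssim1$. We consider $\theta>0$, the negative half-line being similar. Put
\[
\tilde f(\psi,t)=\sum_j\psi(j)\int_0^\infty f(j,\theta)\theta^{-1/2+it}d\theta.
\]
Plancherel's theorem gives
\begin{equation}\label{planch}
\mathcal T_c(f,g)=\frac1{2\pi\phi(c)}\sum_{\psi\bmod c}\int\tilde f(\overline\psi,-t)\,\tilde g(\psi,t)\sum_p\frac{\overline\psi(p)}{p^{1/2+it}}\,dt.
\end{equation}
The set $\mathcal O$ is a union of $O(Q^2)$ intervals, so partial integration gives $\tilde k_c\ll Q^{10}/|t|$. We may therefore restrict to $|t|\le Q^{100}$.

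Call a pair $(\psi^*,t)$, with $\psi^*$ primitive of conductor at most $Q^2$ and $|t|\le Q^{100}$, large if its prime sum in \eqref{planch} exceeds $\sqrt PZ^{-4}$ in size. Passing to an induced character changes the prime sum by $O(1)$. So the pairs that are not large contribute $\lesssim\sqrt PZ^{-4}$, by Cauchy's inequality. Apply the hybrid large sieve to the $l$-th power of the prime sum, with $l=\lceil104/\eta\rceil$. This shows that the large pairs have total measure $O(Z^{8l})=Z^{O(1)}$.

Fix a large pair. For each $c\in\mathcal C$ there is at most one $\psi\bmod c$ induced by $\psi^*$, and
\[
\sum_c\frac{|\tilde k_c(\psi,t)|^2}{\phi(c)}\lesssim\mu.
\]
For the first term of \eqref{k} this is Lemma 3(iii). For the second it follows from \eqref{gram} on dyadic ranges of $\theta$, the range $\theta<Q^{-100}$ being trivial. By Cauchy's inequality, the large pairs contribute $\lesssim(PZ^{O(1)}\mu)^{1/2}\le1$ in all.

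Thus $\Sigma'\lesssim\sqrt PZ^{-4}$. This proves Proposition 4, and with it the Theorem.

\end{document}
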